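# The hyperbolic circle problem on the diagonal: optimal variance, and the exponent 7/12 for almost every centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(z,X)$ count the $\mathrm{PSL}_2(\mathbb Z)$-translates of $z$ in the hyperbolic disc of area $\pi X$ centred at $z$. We prove that $N(z,X)$ differs from its local average by $O(X^{1/2+\varepsilon})$ in local mean square, and that the exponent $1/2$ is optimal. Hence the local $L^2$-norm of $N(z,X)-3X$ is $O(X^{7/12+\varepsilon})$, improving Biró's exponent $9/14$. We also prove that $N(z,X)=3X+O_{z,\varepsilon}(X^{7/12+\varepsilon})$ for almost every $z$, improving Selberg's exponent $2/3$.

## 1. Introduction

Let $\Gamma=\mathrm{PSL}_2(\mathbb Z)$, $d\mu=y^{-2}dx\,dy$ and $u(z,z')=|z-z'|^2/(4\,\Im z\,\Im z')$. Put
$$N(z,X)=\#\{\gamma\in\Gamma:\ 4u(\gamma z,z)\le X\}.$$
(The usual condition is $4u+2\le X$. The shift affects none of the statements below.) Fix a compact set $\Omega\subset\mathbb H$ and a nonnegative $\psi\in C_c^\infty(\mathbb H)$ with $\int\psi\,d\mu=1$, and let
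$$M(X)=\int\psi(z)N(z,X)\,d\mu(z).$$

### Previous results

Selberg proved that $N(z,X)=3X+O_z(X^{2/3})$; see [I2, Theorem 12.1]. The conjectured error is $O(X^{1/2+\varepsilon})$ [PhR]. Petridis and Risager [PR, Theorem 1.1] proved
$$M(X)=3X+O(X^{7/12+\varepsilon}).\tag{1}$$
Biró [B1] proved
$$\|N(\cdot,X)-3X\|_{L^2(\Omega)}\ll X^{9/14+\varepsilon}.$$
In [B2] he lowered $9/14$ conditionally on a twisted Linnik–Selberg conjecture for Salié sums.

More is known when the centre and the orbit point are independent. For cocompact groups, Chatzakos and Dimakis [CD] fix one point and obtain square-root cancellation for almost every choice of the other; see also [V]. Their proof uses the orthogonality of the Laplace eigenfunctions $\phi_j$. It gives no information on the diagonal, where the spectral expansion involves the non-orthogonal functions $|\phi_j|^2$.

### New results

All three theorems are unconditional.

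**Theorem 1.** For $X\ge2$,
$$\|N(\cdot,X)-M(X)\|_{L^2(\Omega)}\ll X^{1/2+\varepsilon}.$$
If $\Omega$ has nonempty interior, the left side is not $o(X^{1/2})$. In view of (1),
$$\|N(\cdot,X)-3X\|_{L^2(\Omega)}\ll X^{7/12+\varepsilon}.$$

This determines the exponent of the spatial variance. It also shows that the conjecture in local mean square is equivalent to the conjecture for the single function $M(X)$.

**Theorem 2.** For $A\ge 2$,
$$\Big\|\sup_{2\le X\le A}|N(\cdot,X)-3X|\Big\|_{L^2(\Omega)}\ll A^{7/12+\varepsilon}.$$
Consequently $N(z,X)=3X+O_{z,\varepsilon}(X^{7/12+\varepsilon})$ for almost every $z\in\mathbb H$.

We do not improve Selberg's bound at any specified point, and we do not improve (1).

Theorem 1 rests on the following inequality. Luo and Sarnak [LS] proved it with a norm involving high derivatives of $F$ in place of the $L^2$-norm.

**Theorem 3.** Let $\phi_j$ be the orthonormal Hecke–Maass cusp forms for $\Gamma$, with eigenvalues $\frac14+t_j^2$. If $F\in L^2(\Omega)$ and $\int_\Omega F\,d\mu=0$, then
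$$\sum_{t_j\le T}\Big|\int_\Omega F|\phi_j|^2d\mu\Big|^2\ll T^{1+\varepsilon}\|F\|_{L^2(\Omega)}^2 .$$

### Method and credits

In §6 we adapt one step of Frolenkov's proof [F] of the Khan–Young bound for the second moment of $L(\frac12,\mathrm{sym}^2\phi_j)$. These $L$-values arise by testing $|\phi_j|^2$ against an Eisenstein series. Frolenkov uses a reciprocity formula to replace a spectral average by a sum of Zagier $L$-series indexed by traces. He then factors a difference of two squares as $qr$, treats $l=qr$ as one variable, and finishes with a large sieve.

We work with an arbitrary test function. A similar substitution $n^2-m^2=4qr$, $l=qr$ appears in §§3 and 5, and an analogue of the reciprocity formula in §6. Frolenkov's Voronoi summation and quadratic large sieve are not used. We use the spectral large sieve and a count of pairs of quadratic forms.

Several other ideas are borrowed.

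- Applying the spectral large sieve to $\lambda_j(q)\lambda_j(r)$ goes back to [LS].
- Proposition 5.2 is a form of the time-averaging argument of quantum ergodicity [Ze].
- Lemma 6.2 is a spectral form of Linnik's basic lemma [ELMV]. Pairs of forms were brought into this problem in [B1].
- The passage from a Sobolev inequality in the radius to almost-everywhere bounds is as in [CD].

## 2. Preliminaries

We write $t\sim T$ for $T\le t<2T$, and $e(x)=e^{2\pi ix}$. The value of $\varepsilon$ may change from line to line. Implied constants may depend on $\varepsilon$, $\psi$ and the compact sets involved.

In proving upper bounds we may enlarge $\Omega$, so we assume $\operatorname{supp}\psi\subset\Omega$. Write $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$, and put $f^\circ=f-\int\psi f\,d\mu$. The map $f\mapsto f^\circ$ is bounded on $L^2(\Omega)$ and kills constants.

### Quoted results

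**(F1)** We have
$$\phi_j(z)=\rho_j\sqrt y\sum_{q\ne0}\lambda_j(q)K_{it_j}(2\pi|q|y)e(qx).$$
Here $t_j>1$, the $\lambda_j(q)$ are real, $\lambda_j(-q)=\epsilon_j\lambda_j(q)$ with $\epsilon_j=\pm1$, and
$$\lambda_j(q)\lambda_j(r)=\sum_{d\mid(q,r)}\lambda_j(qr/d^2).\tag{2}$$
There are $O(\tau)$ parameters $t_j$ in $[\tau,\tau+1]$, and $\sum_{t_j\le T}|\phi_j(z)|^2\ll T^2$ on compact sets [I2]. The numbers $\alpha_j=|\rho_j|^2/\sinh\pi t_j$ satisfy $t_j^{-\varepsilon}\ll\alpha_j\ll t_j^\varepsilon$ [I1, HL].

**(F2)** (Jutila [J], with the weights removed by (F1).) For $1\le G\le T$,
$$\sum_{T\le t_j\le T+G}\Big|\sum_{l\le L}c_l\lambda_j(l)\Big|^2\ll (TL)^\varepsilon(TG+L)\sum_l|c_l|^2 .$$

**(F3)** (Dixon–Ferrar; see [L, Problems to Chapter 5].) For $a,b,t>0$,
$$K_{it}(a)K_{it}(b)=\frac{\pi}{2\sinh \pi t}\int_{|\log(a/b)|}^\infty J_0\big(\sqrt{2ab\cosh v-a^2-b^2}\,\big)\sin(tv)\,dv .$$

**(F4)** For $t\ge2$, the Eisenstein series $E(z,\frac12+it)$ has supremum $O(t^{3/8+\varepsilon})$ on $\Omega$ [Y]. Its $L^2(\Omega)$-norm is $O(t^\varepsilon)$ by the Maass–Selberg relations. Also $E(z,\frac12)=0$. By Minkowski's inequality,
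$$\mathcal E(z):=\int_0^\infty t^{-3/2}|E(z,\tfrac12+it)|^2dt\quad\text{belongs to }L^2(\Omega).$$

**(F5)** (Biró [B1, Lemmas 2.1 and 3.1].) Let $D=n^2-4$ with $n\ge3$. The integral binary quadratic forms of discriminant $D$ fall into $O(n^{1+\varepsilon})$ classes. For $f\ne\pm D$, the number of $\mathrm{SL}_2(\mathbb Z)$-classes of pairs of such forms with $b_1b_2-2a_1c_2-2a_2c_1=f$ is
$$\ll|f^2-D^2|^\varepsilon\max\{k:\ k^2\mid D,\ k\mid f\}.$$

**(F6)** (Hörmander; see [S, Chapter IX, §1].) Suppose that $a$, the real function $\Phi$, and their derivatives are bounded on a fixed neighbourhood of $[1,2]^2$, and that $|\Phi_{xy}|\gg1$ there. Then the operator on $L^2[1,2]$ with kernel $a\,e^{i\lambda\Phi}$ has norm $O(\lambda^{-1/2})$ for $\lambda>0$.

### Two lemmas

**Lemma 2.1.** Let $1\le G\le T$, $L\ll T^2$ and $c_l\in C^1(\mathbb R)$. Then
$$\sum_{t_j\sim T}\Big|\sum_{l\le L}c_l(t_j)\lambda_j(l)\Big|^2\ll T^\varepsilon\Big(T+\frac LG\Big)\sum_l\int_T^{2T}\big(|c_l|^2+G^2|c_l'|^2\big)dt .$$

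*Proof.* Divide $[T,2T]$ into intervals $I$ of length $\asymp G$. For $t_j\in I$, apply
$$|f(t_j)|^2\ll G^{-1}\int_I(|f|^2+G^2|f'|^2)\,dt$$
to $f(t)=\sum_l c_l(t)\lambda_j(l)$. Then use (F2) for each fixed $t$. ∎

The next lemma allows us to ignore constant Fourier terms.

**Lemma 2.2.** Suppose $\Omega\subset\{Y^{-1}\le y\le Y\}$ with $Y>1$, and let $\Pi=[0,1]\times[(4Y)^{-1},Y]$. Let $f$ be continuous and $\Gamma$-invariant, and put $f_0(y)=\int_0^1f(x+iy)\,dx$. Then
$$\|f^\circ\|_\Omega\ll\|f-f_0\|_{L^2(\Pi)}.$$

*Proof.* Put $g=f-f_0$. For $y\in[Y^{-1},Y]$ and $y'\in[(4Y)^{-1},(2Y)^{-1}]$, let $z=\sqrt{y/y'-y^2}+iy$. Then $\Im(-1/z)=y'$, so
$$f_0(y)-f_0(y')=g(-1/z)-g(z).$$
Since $yy'\le\frac12$, the map $(y,y')\mapsto z$ is a diffeomorphism onto a compact set, with Jacobian $\asymp1$. As $g$ is periodic in $x$,
$$\iint|f_0(y)-f_0(y')|^2dy\,dy'\ll\|g\|^2_{L^2(\Pi)}.$$
Let $c$ be the average of $f_0(y')$. Then $\|f-c\|_\Omega\ll\|g\|_{L^2(\Pi)}$, and $f^\circ=(f-c)^\circ$. ∎

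## 3. Proof of Theorem 3

Call $F=\sum_{m\neq0}F_m(y)e(-mx)$ *admissible* if all $F_m$ are supported in a fixed compact subset of $(0,\infty)$ and $\|F\|^2:=\sum_m\|F_m\|_2^2$ is finite. Put
$$\mu_j(F)=\int_0^\infty\!\!\int_0^1F|\phi_j|^2d\mu,\qquad H_m(\xi)=\int_0^\infty F_m(y)J_0(2\pi\xi y)\frac{dy}y .$$

The radial function $H_m(|\cdot|)$ on $\mathbb R^2$ is the Fourier transform of the compactly supported function $F_m(|\cdot|)/(2\pi|\cdot|^2)$. Its Hessian has eigenvalues $H_m''$ and $H_m'/\xi$. By Cauchy–Schwarz and Plancherel, each $\mathcal H\in\{H_m,H_m',H_m'',H_m'/\xi\}$ satisfies
$$\sup|\mathcal H|^2+\int_0^\infty|\mathcal H|^2(1+\xi)\,d\xi\ll\|F_m\|_2^2.\tag{3}$$

For nonzero integers $q,r$, put
$$m=q-r,\qquad n=q+r,\qquad\text{so that}\quad n^2-m^2=4qr .$$
Let $t_j\sim T$. Insert the Fourier expansion of $\phi_j$, truncate using $K_{it}(x)\ll e^{-x}$ for $x\gg1$, and apply (F3). For a large constant $C$ this gives
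$$\mu_j(F)=\frac\pi2\alpha_j\sum_{\substack{q,r\neq0\\ 0<|m|\le CT,\ |n|\le CT}}\lambda_j(q)\lambda_j(r)\,a_{m,n}(t_j)+O(e^{-T}\|F\|),\tag{4}$$
where
$$a_{m,n}(t)=\int_{v_0}^\infty H_m(\xi)\sin(tv)\,dv,\qquad v_0=\big|\log|q/r|\big|,\qquad \xi^2=2|qr|\cosh v-q^2-r^2 .$$
The integrand decays exponentially in $v$, because $H_m(\xi)\ll\xi^{-1/2}\|F_m\|_2$. A direct computation gives
$$dv=\frac{\xi\,d\xi}{|qr|\sinh v}=\frac{2\xi\,d\xi}{\sqrt{(\xi^2+m^2)(\xi^2+n^2)}}.\tag{5}$$
Since $\max(|m|,|n|)=|q|+|r|$ and $v^2\ll\sinh v$, it follows from (3) and (5) that
$$\int|H_m|^2\sinh v\,dv\ll\frac{\|F_m\|_2^2}{|qr|},\qquad \int|H_m|^2(1+v^2)\,dv\ll\frac{\|F_m\|_2^2}{|q|+|r|}.\tag{6}$$

Apply (2) in (4). Fix $d$ and the sign of $qr$, and restrict $l=|qr|/d^2$ to a dyadic range $l\sim L$. Split the $v$-integral into $O(\log 2T)$ ranges $I$, each with a parameter $G\in[1,T]$:

- the range $v\le1/T$, with $G=T$;
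- dyadic ranges inside $[1/T,1]$, with $G\asymp1/v$;
- the range $v\ge1$, with $G=1$.

Since $L\ll T^2$, on every range
$$(T+L/G)(1+G^2v^2)\ll T(1+v^2)+L\sinh v.$$
If $a$ is the part of $a_{m,n}$ coming from $I$, Plancherel's theorem in $t$ gives
$$\int_{\mathbb R}(|a|^2+G^2|a'|^2)\,dt\ll\int_I|H_m|^2(1+G^2v^2)\,dv.$$
Each $l$ arises from $O(T^\varepsilon)$ pairs $(q,r)$. By Lemma 2.1 and (6), the square of this part of (4), summed over $t_j\sim T$, is
$$\ll T^\varepsilon\sum_{d\mid q,\ d\mid r}\|F_m\|_2^2\Big(\frac T{|q|+|r|}+\frac1{d^2}\Big)\ll\frac{T^{1+\varepsilon}}d\sum_{\substack{d\mid m\\0<|m|\le CT}}\|F_m\|_2^2 .$$
Sum over $d\le CT$ using the inequalities of Minkowski and Cauchy–Schwarz. Since $m\ne0$, the divisor bound yields
$$\sum_{t_j\sim T}|\mu_j(F)|^2\ll T^{1+\varepsilon}\|F\|^2$$
for every admissible $F$.

By duality, $f=\sum_{t_j\sim T}b_j|\phi_j|^2$ satisfies $\|f-f_0\|^2_{L^2(\Pi)}\ll T^{1+\varepsilon}\sum|b_j|^2$ for all complex $b_j$. Lemma 2.2 now gives
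$$\Big\|\sum_{t_j\sim T}b_j\big(|\phi_j|^2\big)^\circ\Big\|_\Omega^2\ll T^{1+\varepsilon}\sum_j|b_j|^2 .\tag{7}$$
Theorem 3 follows by duality and dyadic summation. ∎

## 4. Proof of Theorem 1

Let $X$ be large and $2\cosh R=X+2$. The Selberg transform of the indicator function of $4u\le X$ is
$$h_X(t)=2\int_{-R}^R\sqrt{2\cosh R-2\cosh r}\;e^{irt}dr.$$
For $t>0$, move the contour to the vertical rays above $\pm R$. This gives $h_X(t)=\Re\big(e^{iRt}\beta(t,R)\big)$, where
$$\beta(t,R)=-4ie^{R/2}\int_0^\infty e^{-tv}\sqrt{1-e^{iv}}\sqrt{1-e^{-2R-iv}}\,dv,\qquad \partial_R^k\beta\ll_k X^{1/2}t^{-3/2}.\tag{8}$$

Fix a nonnegative $\omega\in C_c^\infty(-1,1)$ of integral $1$. For $U\ge1$ put
$$N_U(z,X)=\int N(z,Xe^{v/U})\,\omega(v)\,dv,$$
and let $h_{X,U}$ be the corresponding average of $h_X$. Integration by parts in $v$ gives
$$h_{X,U}(t)\ll_k X^{1/2}t^{-3/2}(1+t/U)^{-k}.\tag{9}$$
By the pre-trace formula [I2, Theorem 7.4],
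$$N_U(z,X)=\frac3\pi h_{X,U}(i/2)+\sum_jh_{X,U}(t_j)|\phi_j(z)|^2+\frac1{2\pi}\int_0^\infty h_{X,U}(t)|E(z,\tfrac12+it)|^2dt.\tag{10}$$
The last term is $O(X^{1/2}\mathcal E(z))$.

**Upper bound.** Take $U=X^5$. By (7), (9) and (F1), the block $t_j\sim T$ contributes $O(X^{1/2}T^\varepsilon(1+T/U)^{-1})$ to $\|N_U^\circ\|_\Omega$. Together with (F4), this gives $\|N_U^\circ\|_\Omega\ll X^{1/2+\varepsilon}$.

It remains to compare $N$ with $N_U$. Their difference at $z$ is at most the number of $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $|4u(\gamma z,z)-X|\le2X/U$. As $z$ ranges over $\Omega$, only $O(X)$ elements $\gamma$ occur, and $O(X^{1/2})$ of them have $c=0$.

For $c\neq0$ and fixed $y$,
$$4y^2u(\gamma z,z)=|cz^2+(d-a)z-b|^2$$
is a quartic polynomial in $x$ with leading coefficient at least $1$. So each such $\gamma$ occurs on a subset of $\Omega$ of measure $O((X/U)^{1/4})$. Therefore
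$$\|N-N_U\|_\Omega\ll X^{1/2}+X(X/U)^{1/8}\ll X^{1/2}.$$
Since $N^\circ=N-M$, the upper bound follows.

**Optimality.** The function $\sum_{t_j=t_1}|\phi_j|^2$ is real-analytic, is nonzero, and decays in the cusp. So it is nonconstant on every open set. Choose a real smooth $F$ supported in $\Omega$ with
$$\int F\,d\mu=0,\qquad\sum_{t_j=t_1}\int F|\phi_j|^2d\mu\ne0.$$
If $\|N-M\|_\Omega=o(X^{1/2})$, then $X^{-1/2}\int FN_U\,d\mu\to0$ for every fixed $U$.

On the other hand, the binomial series in (8) gives, for fixed $t>0$ and $U$,
$$X^{-1/2}h_{X,U}(t)=\Re\Big(X^{it}\,\frac{2\sqrt\pi\,\Gamma(it)}{\Gamma(\frac32+it)}\int e^{(1/2+it)v/U}\omega(v)\,dv\Big)+o(1).$$
Insert this in (10), using dominated convergence and, for the continuous spectrum, the Riemann–Lebesgue lemma. Up to $o(1)$, the function $X^{-1/2}\int FN_U\,d\mu$ is then an absolutely convergent trigonometric series in $\log X$. For large $U$ its coefficient at frequency $t_1$ is nonzero, so it does not tend to $0$. This contradiction completes the proof. ∎

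## 5. A maximal estimate for spectral blocks

Fix a smooth $\kappa\ge0$ on $[0,\infty)$, supported in $[0,1]$, with $4\pi\int\kappa=1$. For $S\ge1$, let $P_S$ be convolution with the point-pair invariant $\kappa_S(u)=S^2\kappa(S^2u)$. This is an averaging operator at scale $1/S$. It fixes constants, and its Selberg transform satisfies
$$|1-\hat\kappa_S(t)|\ll\min\big(1,(1+|t|)/S\big)\qquad(t\in\mathbb R).\tag{11}$$
We estimate $P_S|\phi_j|^2$ and $(1-P_S)|\phi_j|^2$ separately.

**Proposition 5.1.** For $1\le S\le T^{1/2}$,
$$\sum_{t_j\sim T}\big\|(P_S|\phi_j|^2)^\circ\big\|_\Omega^2\ll T^{1+\varepsilon}S .$$

*Proof.* We may assume that $T$ is large. The operator $P_S$ is self-adjoint and commutes with translations. By Lemma 2.2 and duality,
$$\|(P_S|\phi_j|^2)^\circ\|_\Omega\ll\sup_F|\mu_j(F)|,$$
where $F$ runs over admissible functions with $\|\partial^\alpha F\|\le C_\alpha S^{|\alpha|}$ for all $\alpha$, the $C_\alpha$ being fixed. The extremal $F$ depends on $j$, so we need a majorant for (4) that is independent of $F$.

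Put $S_1=ST^\varepsilon$. We have $\|F_m\|_2\ll_k(S/|m|)^k$ and $H_m(\xi)\ll_k(S/\xi)^k$. With negligible error we may therefore assume $|m|\le S_1$, and multiply $H_m$ by a smooth cutoff equal to $1$ on $[0,S_1/2]$ and to $0$ beyond $S_1$. The bounds (3) remain valid.

By (5), $v=v_0+\theta(n,\xi)$, where
$$\theta(n,\xi)=\int_0^\xi\frac{2\eta\,d\eta}{\sqrt{(\eta^2+m^2)(\eta^2+n^2)}}.$$
Write the sine in $a_{m,n}$ as a difference of two exponentials. They are treated in the same way, so we replace $a_{m,n}(t)$ by $e^{itv_0}b(n)$, where
$$b(n)=\int_0^\infty H_m\,\theta_\xi\, e^{it\theta}d\xi=\frac it\Big(H_m(0)+\int_0^\infty H_m'e^{it\theta}d\xi\Big).\tag{12}$$
Put $Q_0=2T^{1/2+\varepsilon}$, so that $Q_0\ge2S_1$.

*Step 1: the range $|n|<Q_0$.* By (3) and (12), $b(n)\ll T^{-1+\varepsilon}\|F_m\|_2$. So the square of this part of (4) is
$$\ll T^{-2+\varepsilon}\sum_m\Big(\sum_{|n|<Q_0}|\lambda_j(q)\lambda_j(r)|\Big)^2 .$$
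By (2) and (F2), $\sum_{t_j\sim T}|\lambda_j(q)\lambda_j(r)|^2\ll T^{2+\varepsilon}$. The sum over $j$ is therefore $\ll T^\varepsilon S_1Q_0^2\ll T^{1+\varepsilon}S$.

The substitution $(q,r)\mapsto(-r,-q)$ changes the sign of $n$. It remains to treat $Q_0\le n\le CT$.

*Step 2: smoothness of $b$.* Regard $n$ as a real variable and put $W=T/S$. We claim that, uniformly for $t\sim T$,
$$\int_{Q_0}^{CT}\big(W^{-1}|b|^2+W|b'|^2\big)\,dn\ll T^\varepsilon\frac{S}{T^2|m|}\|F_m\|_2^2 .\tag{13}$$

Put $\vartheta=\theta_n/\theta_\xi$. Differentiating the second expression in (12) and integrating by parts gives
$$b'(n)=\frac1{it}\int_0^\infty\Big(H_m''\,\vartheta+\frac{H_m'}\xi\,\xi\vartheta_\xi\Big)e^{it\theta}d\xi .$$

Consider a dyadic box $n\sim Q$, $\xi\sim\Xi$, where $\Xi\le S_1\le Q$, and put $\varsigma=|m|+\Xi$. Say that a function $f$ has *size* $Z$ if $\partial_n^a\partial_\xi^cf\ll_{a,c}ZQ^{-a}\Xi^{-c}$ near this box for all $a,c\geq0$. From the definition of $\theta$:

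- $\theta$ has size $\Xi^2/(\varsigma Q)$;
- $\theta_\xi$ has size $\Xi/(\varsigma Q)$, and $1/\theta_\xi$ has the reciprocal size;
- $\vartheta$ and $\xi\vartheta_\xi$ have size $\Xi/Q$;
- $|\theta_{n\xi}|\asymp\Xi/(\varsigma Q^2)$.

Rescale the box and apply (F6) with $\lambda=T\Xi^2/(\varsigma Q)$. An operator $L^2(d\xi)\to L^2(dn)$ with phase $t\theta$ and amplitude of size $Z$ then has squared norm $O(Z^2\varsigma Q^2/(T\Xi))$. Hence the parts of $b$ and $b'$ coming from this box have squared $L^2(dn)$-norms
$$\ll\frac1{T\varsigma}\int_{\xi\sim\Xi}|H_m|^2\xi\,d\xi\qquad\text{and}\qquad\ll\frac{\varsigma}{T^3}\int_{\xi\sim\Xi}\big(|H_m''|^2+|H_m'/\xi|^2\big)\xi\,d\xi$$
respectively. By (3), both integrals are $\ll\min(1,\Xi^2)\|F_m\|_2^2$. Since $|m|\le\varsigma\le2S_1$, summation over the boxes proves (13).

*Step 3: the large sieve.* Divide $[Q_0,CT]$ into intervals $I$ of length $\asymp W$, with right endpoints $\nu_I$. Put
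$$B_{j,m,I}(\nu)=\sum_{n\in I,\ n\le\nu}\lambda_j(q)\lambda_j(r)e^{it_jv_0},$$
where $n\equiv m\pmod2$. Apply partial summation on each $I$, followed by Cauchy–Schwarz, the bound
$$|b(\nu_I)|^2\ll\int_I(W^{-1}|b|^2+W|b'|^2)\,dn,$$
and (13). The square of the remaining part of (4) is
$$\ll T^\varepsilon\sum_{0<|m|\le S_1}\frac S{T^2|m|}\sum_I\Big(|B_{j,m,I}(\nu_I)|^2+\frac1W\int_I|B_{j,m,I}(\nu)|^2d\nu\Big).$$
This expression is independent of $F$. There are $O(T/W)$ intervals $I$, so it suffices to prove
$$\sum_{t_j\sim T}|B_{j,m,I}(\nu)|^2\ll T^{2+\varepsilon}W.\tag{14}$$

Restrict further to $n\sim Q$. Then $|\partial v_0/\partial n|=2|m|/(n^2-m^2)\ll|m|/Q^2$. So $v_0$ stays within $O(T^{1+\varepsilon}/Q^2)$ of a constant $v_*$, and we may discard the factor $e^{it_jv_*}$.

Apply (2) and fix $d\mid m$. The integers $l=(n^2-m^2)/(4d^2)$ are distinct and $O(Q^2)$, and there are $O(W)$ of them. Lemma 2.1 with $c_l(t)=e^{it(v_0-v_*)}$ and $G=\min(T,Q^2/T)$ gives (14). ∎

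**Proposition 5.2.** Let $\tau\sim T$ and $S=T^{1/2}$. For all complex $b_j$,
$$\Big\|\sum_{\tau\le t_j<\tau+1}b_j(1-P_S)|\phi_j|^2\Big\|_\Omega^2\ll T^{1/2+\varepsilon}\sum_j|b_j|^2 .$$

*Proof.* Let $F_*\in L^2(\Omega)$ have norm $1$, and put $F=(1-P_S)F_*$ on $\mathbb H$. By duality it suffices to show that
$$\sum_{\tau\le t_j<\tau+1}\Big|\int_{\mathbb H} F|\phi_j|^2d\mu\Big|^2\ll T^{1/2+\varepsilon}.\tag{15}$$

Fix an even function $\eta(t)=\int g(r)e^{irt}dr$ with $g\in C_c^\infty(-\frac12,\frac12)$, such that $\eta\ge0$ on $\mathbb R$ and $\eta\ge1$ on $[-1,1]$. Let $k_0$ be the real point-pair invariant with Selberg transform $h(t)=\eta(t-\tau)+\eta(t+\tau)$. It vanishes at distances greater than $\frac12$. Put $k=k_0*k_0$.

The kernel
$$\mathcal K(z,z')=\int k_0(z,\zeta)F(\zeta)k_0(\zeta,z')\,d\mu(\zeta)$$
is supported in a fixed compact subset of $\mathbb H\times\mathbb H$. Its integral against $\overline{\phi_j(z)}\phi_j(z')$ equals $h(t_j)^2\int F|\phi_j|^2d\mu$. By Bessel's inequality on $(\Gamma\backslash\mathbb H)^2$, the left side of (15) is
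$$\ll\iint|\mathcal K|^2=\iint F(z)\overline{F(z')}\,k(z,z')^2\le\sup_{t\ge0}|1-\hat\kappa_S(t)|^2\,\big|\widehat{k^2}(t)\big|.$$
The last step is the spectral theorem on $L^2(\mathbb H)$. By (11), it is enough to prove
$$\widehat{k^2}(t)\ll \frac{T^{1+\varepsilon}}{1+t}+T^{1/2}\qquad(t\ge0).\tag{16}$$

For $0<r\le1$ and $t\geq 0$, Mehler's integral gives the standard representation of the spherical function
$$\varphi_t(r)=\Re\big(e^{itr}p_t(r)\big),\qquad |p_t|+|rp_t'|\ll(1+tr)^{-1/2}.$$
The inversion formula $k(r)=\frac1{2\pi}\int_0^\infty h(t)^2\varphi_t(r)\,t\tanh\pi t\,dt$ therefore gives
$$k(r)=\Re\big(e^{i\tau r}p(r)\big),\qquad|p|+|rp'|\ll T(1+Tr)^{-1/2}.$$
Thus $\widehat{k^2}(t)=2\pi\int_0^1k^2\varphi_t\sinh r\,dr$ is a sum of boundedly many integrals $\int_0^1e^{i\lambda r}a(r)\,dr$, where
$$\lambda\in\{\pm t,\ \pm2\tau\pm t\},\qquad |a|+|ra'|\ll T(1+tr)^{-1/2}.$$
The trivial bound $T(1+t)^{-1/2}$ gives (16) for $t\le1$ and for $t\ge\tau$. For $1<t<\tau$ we have $|\lambda|\ge t$. Estimating trivially on $[0,1/t]$ and integrating by parts on $[1/t,1]$ gives (16) again. ∎

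For a function $f(z,X)$ and a fixed $C>1$, define
$$\mathfrak N(f)=\Big\|\sup_{A/C\le X\le CA}|f(\cdot,X)|\Big\|_\Omega .$$
Our estimates hold for every $\Omega$ and $C$, so we may enlarge both when needed. We have $\mathfrak N(f^\circ)\ll\mathfrak N(f)$. Also $\sup_X|P_Sf|\le P_S\sup_X|f|$. Hence bounds for $\mathfrak N$ are preserved by $P_S$, and likewise by the averaging in $X$ that defines $N_U$.

Put $\Sigma_T(z,X)=\sum_{t_j\sim T}h_X(t_j)|\phi_j(z)|^2$.

**Corollary 5.3.** For large $A$ and $1\le S\le T^{1/2}$,
$$\mathfrak N\big((P_S\Sigma_T)^\circ\big)\ll A^{1/2}S^{1/2}T^\varepsilon,\qquad \mathfrak N(\Sigma_T^\circ)\ll A^{1/2}T^{1/4+\varepsilon}.$$

*Proof.* By (8), Cauchy–Schwarz and Proposition 5.1, the first norm is
$$\ll A^{1/2}T^{-3/2}\cdot T\cdot(T^{1+\varepsilon}S)^{1/2}.$$

For the second bound take $S=T^{1/2}$. It remains to treat $(1-P_S)\Sigma_T$. Split $[T,2T)$ into $O(T)$ windows of length at most $1$. A window starting at $\tau$ contributes at most $|f(z,R)|$, where
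$$f=\sum_je^{iR(t_j-\tau)}\beta(t_j,R)\,(1-P_S)|\phi_j|^2 .$$
The variable $R$ ranges over an interval of length $\asymp1$, so $\sup_R|f|^2\ll\int(|f|^2+|\partial_Rf|^2)\,dR$. The coefficients of $f$ and $\partial_Rf$ are $O(A^{1/2}T^{-3/2})$, and there are $O(T)$ of them. Proposition 5.2 gives $\mathfrak N(f)\ll A^{1/2}T^{-3/4+\varepsilon}$. Now sum over the windows. ∎

The second bound suffices for Theorem 2 when $T\le A^{1/3}$. For larger $T$ we use reciprocity.

## 6. Reciprocity

Let $n\ge3$ and $D=n^2-4$. An element $\gamma\in \mathrm{SL}_2(\mathbb Z)$ of trace $n$ has an axis $\ell_\gamma$ and a centraliser $\Gamma_\gamma$ in $\Gamma$. If $\rho$ is the distance from $z$ to $\ell_\gamma$, then $4u(\gamma z,z)=D\cosh^2\rho$. Put
$$Z_n(z,s)=\sum_{\operatorname{tr}\gamma=n}\big(4u(\gamma z,z)\big)^{-s},\qquad \mathcal P_n(\phi)=\sum_{\{\gamma\}:\ \operatorname{tr}\gamma=n}\ \int_{\Gamma_\gamma\backslash\ell_\gamma}\phi .$$
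The second sum runs over conjugacy classes, and the integrals are with respect to arc length.

A ball of radius $r$, whatever its centre, meets $O_n(e^r)$ of these axes. So for $\Re s>\frac12$ the series $Z_n$ converges absolutely and is bounded in $z$.

**Lemma 6.1.** Let $\phi$ be a Maass cusp form or a unitary Eisenstein series, with spectral parameter $t$. For $\Re s>\frac12$,
$$\int_{\Gamma\backslash\mathbb H}Z_n(z,s)\phi(z)\,d\mu=D^{-s}g(s,t)\,\mathcal P_n(\phi),$$
where
$$g(s,t)=\sqrt\pi\,\frac{\Gamma(s-\frac14+\frac{it}2)\,\Gamma(s-\frac14-\frac{it}2)}{\Gamma(s)^2}.$$

For Eisenstein series, $\mathcal P_n(\phi)$ is an explicit multiple of Zagier's $L$-series $\mathscr L_{n^2-4}(\frac12+it)$ [Za]. That case corresponds to the reciprocity formula used in [F].

*Proof.* Unfold, and use Fermi coordinates about each axis. The integral of $\phi$ along the closed curve at signed distance $\rho$ from the axis solves
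$$Ly=-(\tfrac14+t^2)y,\qquad L=\partial_\rho^2+\tanh\rho\,\partial_\rho.$$
Its odd part contributes nothing. So the left side equals $D^{-s}G(s)\mathcal P_n(\phi)$, where
$$G(s)=\int_{\mathbb R} y_t(\rho)\cosh^{1-2s}\!\rho\,d\rho$$
and $y_t$ is the even solution with $y_t(0)=1$. Both $y_t$ and $y_t'$ are bounded.

We have $L\cosh^{-a}\rho=a(a-1)\cosh^{-a}\rho-a^2\cosh^{-a-2}\rho$. Integration by parts therefore gives
$$s^2G(s+1)=\big((s-\tfrac14)^2+\tfrac{t^2}4\big)G(s).$$
The function $g(s,t)$ satisfies the same recursion. Both $G(s+k)$ and $g(s+k,t)$ are asymptotic to $\sqrt{\pi/k}$ as $k\to\infty$. Hence $G=g$. ∎

Write $\int\cdots d\phi$ for the sum over cusp forms plus the integral over Eisenstein series with measure $dt/4\pi$.

**Lemma 6.2.** For $V\ge1$,
$$\int_{1+|t_\phi|\sim V}|\mathcal P_n(\phi)|^2d\phi\ll n^\varepsilon\Big(\frac{n^2}V+nV\Big).$$

*Proof.* Let $\Delta$ be the nonnegative Laplacian and $C_0$ a large constant. Put
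$$k=V^{-2}\Delta(\kappa_{C_0V}*\kappa_{C_0V}).$$
Then $k(u)$ is supported in $u\le V^{-2}$, satisfies $k\ll V^2$, and has $\int_0^\infty k(u)\,du=0$. Its Selberg transform is nonnegative on the spectrum, and by (11) it is $\gg1$ for $1+|t|\sim V$.

Apply $\mathcal P_n$ in both variables to the spectral expansion of the automorphic kernel of $k$. The quantity to be estimated is
$$\ll\sum_{\{\gamma_1\}}\sum_{\gamma_2}\int_{\Gamma_{\gamma_1}\backslash\ell_{\gamma_1}}\int_{\ell_{\gamma_2}}k,$$
where $\gamma_1,\gamma_2$ have trace $n$. The map $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto(c,d-a,-b)$ identifies such matrices equivariantly with the forms of discriminant $D$. Each closed geodesic has length $O(\log n)$. By (F5), the terms $\gamma_2=\gamma_1^{\pm1}$ contribute $O(n^{1+\varepsilon}V)$.

The remaining terms unfold to a sum of $I=\int_{\ell_{\gamma_1}}\int_{\ell_{\gamma_2}}k$ over $\Gamma$-classes of pairs. The two axes are distinct. They have no common endpoint, since the endpoints of an axis are conjugate quadratic irrationals.

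With $f$ as in (F5), the number $|f|/D$ is the cosine of the angle between the axes if they cross, and the hyperbolic cosine of their distance otherwise. Put
$$\nu=\big||f|-D\big|\ge1,\qquad \delta=\sqrt{\nu/2D}.$$
Any integer dividing both $D$ and $f$ divides $\nu$. So by (F5), for $0<\delta_0\le1$ the number of classes with $\delta\le\delta_0$ is
$$\ll D^\varepsilon\sum_{e^2\mid D}e\cdot\frac{2D\delta_0^2}{e}\ll D^{1+\varepsilon}\delta_0^2 .\tag{17}$$

Parametrise the axes by arc lengths $b+a$ and $b-a$, measured from the intersection point or from the common perpendicular. With suitable orientations, hyperbolic trigonometry gives
$$u=\begin{cases}(1-\delta^2)\sinh^2a+\delta^2\sinh^2b&\text{if the axes cross (then }\delta^2\le\frac12),\\ (1+\delta^2)\sinh^2a+\delta^2\cosh^2b&\text{otherwise.}\end{cases}$$
On the support of $k$ we have $a\ll1/V$ and $b\ll\log D$, so $I\ll V\log D$. By (17), the pairs with $\delta\le1/V$ contribute $O(D^{1+\varepsilon}/V)$.

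If $\delta>1/V$, only crossing pairs contribute. For these, a change of variables gives
$$I=2\iint_{\mathbb R^2}\frac{k(\xi^2+\eta^2)\,d\xi\,d\eta}{\sqrt{(1-\delta^2+\xi^2)(\delta^2+\eta^2)}} .$$
On the support of $k$, the reciprocal of the square root is a constant plus $O(\delta^{-3}V^{-2})$. The constant contributes nothing, because $\int k\,du=0$. Hence $I\ll\delta^{-3}V^{-2}$. By (17) and dyadic summation, these pairs also contribute $O(D^{1+\varepsilon}/V)$. ∎

From now on let
$$S=A^{1/6},\qquad U_0=A^{1/3},\qquad U_1=A^{1/2}.$$

**Proposition 6.3.** We have $\mathfrak N\big((1-P_S)(N_{U_1}-N_{U_0})\big)\ll A^{7/12+\varepsilon}$.

*Proof.* For $z$ in a compact set, the matrices counted have entries $O(A^{1/2})$. By the divisor bound, $O(A^{1/2+\varepsilon})$ of them have $|\operatorname{tr}\gamma|\le2$, and we discard these. The remaining traces satisfy $3\le n\ll A^{1/2}$, since $4u(\gamma z,z)\ge n^2-4$.

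Let $\mathcal T$ be a set of such traces and let $\frac12<\sigma\le\frac34$. By Mellin inversion, its contribution is
$$\frac1{2\pi i}\int_{(\sigma)}\Psi(s)X^s\mathcal Z(z,s)\,ds,\qquad \mathcal Z=(1-P_S)\sum_{n\in\mathcal T}Z_n,$$
where
$$\Psi(s)=\frac1s\int\big(e^{sv/U_1}-e^{sv/U_0}\big)\omega(v)\,dv\ll_k\frac{(1+|s|/U_1)^{-k}}{U_0+|s|}.$$
Write $s=\sigma+i\tau$. By Cauchy–Schwarz, the range $1+|\tau|\sim\Lambda$ contributes a function whose squared $\mathfrak N$-norm is
$$\ll\frac{A^{2\sigma}\Lambda\,J}{(U_0+\Lambda)^2}\Big(1+\frac\Lambda{U_1}\Big)^{-2k},\qquad J=\int_{1+|\tau|\sim\Lambda}\|\mathcal Z(\cdot,s)\|^2_{L^2(\Gamma\backslash\mathbb H)}d\tau.\tag{18}$$

The operator $1-P_S$ kills constants. So Parseval's formula and Lemma 6.1 give
$$J=\int|1-\hat\kappa_S(t_\phi)|^2\int_{1+|\tau|\sim\Lambda}|g(s,t_\phi)|^2\Big|\sum_{n\in\mathcal T}\frac{\overline{\mathcal P_n(\phi)}}{(n^2-4)^s}\Big|^2d\tau\,d\phi .$$
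By Stirling's formula,
$$|g(s,t)|^2\ll\Lambda^{1/2-2\sigma}\big(1+\big||\tau|-|t|/2\big|\big)^{2\sigma-3/2}e^{-\pi\max(0,|t|-4\Lambda)} .$$
The Montgomery–Vaughan mean value theorem [MV] gives, for every interval $I$,
$$\int_I\Big|\sum_nc_n(n^2-4)^{-i\tau}\Big|^2d\tau\ll\sum_n(|I|+n)|c_n|^2.$$
Splitting dyadically according to $1+\big||\tau|-|t_\phi|/2\big|$, we see that the inner integral in $J$ is
$$\ll\Lambda^\varepsilon e^{-\pi\max(0,|t_\phi|-4\Lambda)}\sum_{n\in\mathcal T}n^{-4\sigma}\big(1+n\Lambda^{1/2-2\sigma}\big)|\mathcal P_n(\phi)|^2 .$$
Now (11) and Lemma 6.2, summed over dyadic $V$, give
$$J\ll(A\Lambda)^\varepsilon\sum_{n\in\mathcal T}n^{-4\sigma}\big(1+n\Lambda^{1/2-2\sigma}\big)\Big(\frac{n^2}S+n\Lambda\Big).$$

*Large traces.* For $U_0<n\ll A^{1/2}$, take $\sigma=\frac34$. Since $A^{1/2}/S=U_0$,
$$J\ll(A\Lambda)^\varepsilon\Big(1+\frac\Lambda{U_0}+\frac{U_0}\Lambda\Big).$$
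Hence
$$\frac{A^{2\sigma}\Lambda J}{(U_0+\Lambda)^2}\ll(A\Lambda)^\varepsilon\frac{A^{3/2}}{U_0}=(A\Lambda)^\varepsilon A^{7/6}.$$

*Small traces.* For $3\le n\le U_0$, take $\sigma=\frac12+\varepsilon$. Then
$$J\ll(A\Lambda)^\varepsilon\Big(\frac{U_0}S+\Lambda+\frac{U_0^2}{S\Lambda^{1/2}}+U_0\Lambda^{1/2}\Big).$$
Since $S=U_0^{1/2}$,
$$\frac{A^{2\sigma}\Lambda J}{(U_0+\Lambda)^2}\ll(A\Lambda)^\varepsilon AU_0^{1/2}=(A\Lambda)^\varepsilon A^{7/6}.$$

Insert these bounds in (18), take square roots, and sum over dyadic $\Lambda$. ∎

## 7. Proof of Theorem 2

Write
$$N_{U_1}=P_SN_{U_1}+(1-P_S)N_{U_0}+(1-P_S)(N_{U_1}-N_{U_0}),$$
and apply $f\mapsto f^\circ$ to each term. Proposition 6.3 bounds the third term.

In the first two terms insert (10). The constant disappears, and the continuous spectrum contributes $O(A^{1/2})$ to $\mathfrak N$ by (F4). Each dyadic block of the cuspidal sum is an average in $X$ of $\Sigma_T$, so Corollary 5.3 applies.

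- In the second term, (9) shows that only the blocks $T\le U_0A^\varepsilon$ matter. By the second bound of Corollary 5.3, they contribute $O(A^{1/2+\varepsilon}U_0^{1/4})$.
- In the first term, the blocks $T\le U_0$ satisfy the same bound, and the blocks $T>A$ are negligible. For $U_0<T\le A$ we have $S\le T^{1/2}$, so the first bound of Corollary 5.3 gives $O(A^{1/2+\varepsilon}S^{1/2})$.

Since $U_0^{1/4}=S^{1/2}=A^{1/12}$, we obtain $\mathfrak N(N_{U_1}^\circ)\ll A^{7/12+\varepsilon}$.

By (1), $\int\psi N_{U_1}d\mu=3X+O(A^{7/12+\varepsilon})$ for $X\asymp A$. Thus
$$\mathfrak N(N_{U_1}-3X)\ll A^{7/12+\varepsilon}.$$
Monotonicity in $X$ gives
$$N_{U_1}(z,Xe^{-1/U_1})\le N(z,X)\le N_{U_1}(z,Xe^{1/U_1}),$$
and $A/U_1=A^{1/2}$. Hence $\mathfrak N(N-3X)\ll A^{7/12+\varepsilon}$. Summing over dyadic ranges of $X$ proves the maximal inequality.

Finally, fix $\eta>0$. By Chebyshev's inequality, the set of $z\in\Omega$ with
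$$\sup_{2\le X\le2^k}|N(z,X)-3X|>2^{k(7/12+\eta)}$$
has measure $O(2^{-k\eta})$. By the Borel–Cantelli lemma, almost every $z\in\Omega$ lies in only finitely many of these sets. Let $\eta\to0$ along a sequence, and exhaust $\mathbb H$ by compact sets. ∎
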